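\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\A{{\bf A}}
\def\P{{\bf P}}
\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\R{{\bf R}}
\def\Bs{{\bf B}}
\def\Qb{\overline{\bf Q}}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\eps{\varepsilon}
\def\dra{\dashrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ddiv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Canonical models in large residue characteristic]{On the existence of canonical models in large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct canonical models of arithmetic schemes of any dimension. A variety of general type over a discretely valued field of characteristic zero has a canonical model over the valuation ring, as soon as the residue characteristic exceeds a bound depending only on the dimension and the volume. Nothing is assumed on the reduction, and the field is not extended. We prove analogous statements for polarized Calabi-Yau varieties and for Fano varieties. In the Fano case the bound depends on the dimension alone.
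\end{abstract}

\maketitle

\section{Introduction}

The work of Lichtenbaum and Shafarevich on minimal regular models, together with the resolution and contraction theorems of Lipman and Artin, gives the following classical result (see \cite[\S\S 9.3--9.4]{liu}).

\begin{thm}\label{thm:curves}
Let $R$ be an excellent discrete valuation ring with fraction field $F$. A smooth projective curve of genus at least $2$ over $F$ is the generic fiber of a unique normal, flat, projective $R$-scheme with canonical singularities and ample relative dualizing sheaf.
\end{thm}

Such a scheme is called the {\it canonical model}. It is an open problem whether varieties of general type of higher dimension have canonical models over $R$, the generic fiber being now allowed to change birationally. In residue characteristic zero the answer is positive by \cite{bchm}. In mixed characteristic the minimal model program is known for schemes of dimension three with residue characteristic greater than $5$ \cite{bmp}, and for semistable ones \cite{kaw}, \cite{ty}. There are partial results in dimension four, which assume resolution of singularities \cite{hw}. We are not aware of any general existence result in higher dimension.

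Here we solve the problem in every dimension, for all residue characteristics outside a finite set which depends only on the dimension and on the volume.

\begin{thm}\label{thm:main}
For any positive integer $n$ and any $v>0$ there is a positive integer $r=r(n,v)$ with the following property. Let $R$ be a discrete valuation ring in which $r$ is invertible, with fraction field $F$ of characteristic zero. Let $V$ be a smooth projective $F$-variety of general type, of dimension $n$ and volume at most $v$. Then:
\begin{enumerate}
\item[(i)] $V$ has a canonical model $X$ over $R$. It is Cohen-Macaulay, and $\omega_X^{[r]}$ is a very ample line bundle;
\item[(ii)] the canonical ring of any regular, proper, flat $R$-scheme with generic fiber $V$ is finitely generated;
\item[(iii)] the components of the special fiber of $X$ have multiplicity at most $C_nv$, where $C_n$ depends only on $n$.
\end{enumerate}
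\end{thm}

For Fano varieties one looks instead for models with mild singularities, ample anticanonical sheaf and bounded index. This problem was studied for del Pezzo surfaces by Corti \cite{corti} and Koll\'ar \cite{ko97}, and later in \cite{log} and \cite{afk}.

\begin{thm}\label{thm:fano}
For any positive integer $n$ there is a positive integer $r=r(n)$ with the following property. Let $R$ be a discrete valuation ring in which $r$ is invertible, with fraction field $F$ of characteristic zero. Every $n$-dimensional Fano variety over $F$ with canonical singularities is the generic fiber of a normal, flat, projective $R$-scheme $X$ with canonical singularities, such that $\omega_X^{[-r]}$ is a very ample line bundle.
\end{thm}

\begin{cor}\label{cor:global}
If $F$ is a number field, the models of Theorems \ref{thm:main} and \ref{thm:fano} exist over $\cO_F[1/r]$.
\end{cor}

A given variety over a number field has of course such a model away from its own primes of bad reduction. The content of Corollary \ref{cor:global} is that $r$ depends neither on the variety nor on the field, so that primes of arbitrarily bad reduction are covered. Our argument gives no explicit value for $r$, and the problem remains open for the primes dividing $r$.

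Both theorems come from one statement, which also covers Calabi-Yau varieties and fields of positive characteristic. Fix $N$, a polynomial $P$ of degree $n$, a positive integer $\ell$ and $\eps\in\{1,0,-1\}$. A variety $V\subset\P^N_F$ is {\it of type} $(N,P,\ell,\eps)$ if it is geometrically normal, has canonical singularities and Hilbert polynomial $P$, and
$$\omega_V^{[\ell]}\cong\cO_V(\eps).$$
An {\it $r$-model} of $V$ is a normal, Cohen-Macaulay, flat, projective $R$-scheme $X$ with generic fiber $V$ and canonical singularities, together with a very ample line bundle $L$ such that
$$L|_V\cong \cO_V(r)\qquad\text{and}\qquad \omega_X^{[\ell r]}\cong L^{\otimes\eps}.$$

\begin{thm}\label{thm:type}
For any $(N,P,\ell,\eps)$ there is a positive integer $r$ such that, if $R$ is an excellent discrete valuation ring in which $r$ is invertible, every variety of type $(N,P,\ell,\eps)$ over its fraction field has an $r$-model.
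\end{thm}

In particular the special fibers of these models form a bounded family, as they do for curves by the theorem of Artin and Winters \cite{aw}. To pass from Theorem \ref{thm:type} to Theorems \ref{thm:main} and \ref{thm:fano} we use the boundedness theorems of Hacon-McKernan, Takayama and Tsuji \cite{hm}, \cite{taka}, \cite{tsu}, and of Birkar \cite{bab}.

The plan is to run the minimal model program only in characteristic zero, on a family over a base of higher dimension, and to obtain the models over $R$ as slices of the outcome. The difficulty is that the orders of contact of $\Spec R$ with the discriminant of the Hilbert scheme are unbounded, as for the singularities $xy=\pi^k$, where $\pi$ is a uniformizer. We treat $\pi$ as a coordinate $t$ on the base, and introduce a further coordinate for each unbounded order. A resolution of singularities then yields a family $Y\to B$ whose slices along $t=\pi$ are locally toric complete intersections, hence canonical. Let $Y\dra Z$ be its relative canonical model, or a suitable ample model if $\eps\leq0$. By inversion of adjunction this map is an isomorphism at the generic points of the relevant fibers of $Z$. This property is constructible, so it persists in large characteristic, and it suffices to show that the slices of $Z$ are the desired models.

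The closest precedent for this method is Karu's proof of the boundedness of smoothable stable varieties \cite{karu}. He restricts to curves the canonical model of a weakly semistable family. This describes degenerations in characteristic zero after a ramified base change, which is not allowed here. Birkar \cite{btor} constructs bounded toroidal models of fibrations over curves in characteristic zero. Spreading out a toroidalization in order to handle all large primes at once is an idea from Denef's proof of the Ax-Kochen theorem \cite{denef}. We also rely on the polyhedral semistable reduction theorem of Adiprasito, Liu and Temkin \cite{alt}.

\section{Preliminaries}

\subsection{Notation and conventions}
Varieties are geometrically integral. Discrete valuation rings are excellent, which is automatic if the fraction field has characteristic zero. We follow \cite{km} for the terminology of the minimal model program.

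The letter $\Lambda$ denotes the ring of integers of a number field in $\Qb$, with finitely many primes inverted. To {\it enlarge} $\Lambda$ is to replace it by a finite \'etale extension of some $\Lambda[1/m]$ of the same kind. We use freely the spreading out and constructibility results of \cite[\S\S 8--9]{ega}. In particular, a constructible subset of a $\Lambda$-scheme of finite type which contains all its $\Qb$-points is the whole scheme after enlarging $\Lambda$.

\subsection{Canonical singularities over a discrete valuation ring}\label{ss:can}
Let $X$ be a normal, integral, flat $R$-scheme of finite type, with geometrically reduced generic fiber. We write $\omega_X^{[m]}$ for the reflexive powers of the relative dualizing sheaf, viewed as sheaves of rational pluricanonical forms. The scheme $X$ has {\it canonical singularities} if $\omega_X^{[m]}$ is invertible for some $m>0$ and
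$$\mu^*\omega_X^{[m]}\subset\omega_{X'}^{[m]}$$
for every proper birational morphism $\mu:X'\to X$ with $X'$ normal. The condition is local in the \'etale topology. Regular schemes satisfy it, so it may be tested on a single regular $X'$ when there is one (see \cite[\S 2.1]{ko13}).

If $X$ is proper with canonical singularities, then for $a\geq0$ the module $H^0(X,\omega_X^{[a]})$ depends only on the birational class of $X$. Indeed, two such schemes may be compared on the normalized graph of the birational map between them. In particular canonical models are unique. Likewise, let $\overline V\subset\P^N_R$ be the closure of a variety $V\subset\P^N_F$. If $Y\to\overline V$ is proper and birational, and $Y$ has canonical singularities, then
\begin{equation}\label{eq:indep}
H^0(Y,\omega_Y^{[a]}(b))\ \text{ does not depend on }Y.
\end{equation}
This allows us to work over the strict henselization $R^{sh}$.

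\begin{lem}\label{lem:descent}
Let $V$ be of type $(N,P,\ell,\eps)$ over $F$, and let $V'$ be its base change to the fraction field of $R^{sh}$. Suppose that $V'$ has an $r$-model $(X',L')$ with $L'|_{V'}=\omega_{V'}^{[a]}(b)$, where $a\geq 0$. Suppose also that
$$H^0(X',L'^{\otimes k})=H^0(Y',\omega_{Y'}^{[ak]}(bk))\qquad\text{for all }k\geq0,$$
for some proper birational $Y'\to\overline{V'}$ such that $Y'$ has canonical singularities. Then $V$ has an $r$-model.
\end{lem}

\begin{proof}
The module $H^0(X',L'^{\otimes k})$ is a lattice in $H^0(V',\omega_{V'}^{[ak]}(bk))$. By (\ref{eq:indep}) it is stable under the Galois group of $R^{sh}$ over the henselization $R^h$, so it comes from an $R^h$-lattice. Since $R/\pi^m=R^h/\pi^m$ for all $m$, it comes from a unique $R$-lattice $M_k\subset H^0(V,\omega_V^{[ak]}(bk))$. By faithful flatness $\bigoplus M_k$ is a finitely generated $R$-algebra. Set $X=\Proj\bigoplus M_k$ and $L=\cO_X(1)$. The base change of $(X,L)$ to $R^{sh}$ is $(X',L')$, and the properties defining an $r$-model descend. For the two isomorphisms, note that a line bundle on $X$ or $V$ is trivial if and only if it is globally generated and its module of sections has rank one.
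\end{proof}

\subsection{Ample models}\label{ss:ample}
Here the ground field is $\Qb$. Let $f:Y\to B$ be a projective surjective morphism, where $Y$ has canonical singularities. Let $A$ be an $f$-nef Cartier divisor and $c\geq0$ a rational number. Assume that $D=K_Y+cA$ is $f$-big and that its relative section ring is finitely generated. The relative Proj of this ring is the {\it ample model} $\varphi:Y\dra Z$ of $D$. The map $\varphi$ is a birational contraction, $D_Z=\varphi_*D$ is ample over $B$, and on a common resolution $\alpha:W\to Y$, $\beta:W\to Z$ we have
\begin{equation}\label{eq:E}
\alpha^*D=\beta^*D_Z+E,
\end{equation}
with $E$ effective and $\beta$-exceptional (see \cite[Lemma 3.6.6]{bchm}). Conversely, such an equality with $D_Z$ relatively ample characterizes the ample model.

The relative stable base locus of $D$ is $\Bs(D)=\alpha(\Supp E)$, and $\varphi$ is a morphism outside it. As $-E$ is $\alpha$-nef, \cite[Lemma 3.39]{km} gives
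\begin{equation}\label{eq:bs}
\Supp E=\alpha^{-1}(\Bs(D)).
\end{equation}
Suppose that $K_Z$ is $\Q$-Cartier. The divisor $G=\beta^*(D_Z-K_Z)-\alpha^*(cA)$ is $\beta$-exceptional, and it is effective by the negativity lemma. Moreover
\begin{equation}\label{eq:EG}
\alpha^*K_Y=\beta^*K_Z+E+G.
\end{equation}
So $Z$ has canonical singularities, and in particular it is Cohen-Macaulay.

\subsection{Some toric complete intersections}
Let $x$, $y$, $z$ be three finite sets of variables. Let $I_1,\dots,I_h$ be disjoint non-empty sets of indices of the variables $y$, and let $\mu_1,\dots,\mu_h$ be monomials in $x$. Consider the subscheme $Q$ of the affine space over $\Z$ defined by
$$\prod_{i\in I_j}y_i=\mu_j,\qquad j=1,\dots,h.$$

\begin{lem}\label{lem:toric}
{\rm (i)} $Q$ is a normal toric scheme over $\Z$ and a complete intersection. The variety $Q_{\Qb}$ has canonical singularities.

{\rm (ii)} Let $\mu_0\neq1$ be a monomial in $x$ in which every variable $x$ has a positive exponent, invertible in $R$. Then $Q_\pi=\{\mu_0=\pi\}\subset Q_R$ is a flat complete intersection over $R$. It is normal and has canonical singularities.
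\end{lem}

\begin{proof}
(i) The projection of $Q$ to the space of the variables $x$ is a base change of $(y,z)\mapsto(\prod_{i\in I_j}y_i)_j$. So it is flat, and its geometric fibers are reduced complete intersections. Over the torus it is smooth with connected fibers. Hence $Q$ and its geometric fibers over $\Z$ are integral, Cohen-Macaulay and regular in codimension one, therefore normal. The locus where no variable vanishes is a dense torus acting on $Q$. Finally, the discrepancies of a Gorenstein toric variety are integers greater than $-1$.

(ii) Take a toric resolution $\rho:Q'\to Q$ over $\Z$ which is an isomorphism over the smooth locus. This locus contains $\{\mu_0\neq0\}$ and the orbits of codimension one. By (i) we have $\rho^*\omega_Q\subset\omega_{Q'}$. The function $\mu_0$ makes $Q$ and $Q'$ flat local complete intersections over $\A^1_\Z$. Denote by $Q'_\pi\to Q_\pi$ the base change of $\rho$ along $\pi:\Spec R\to\A^1_\Z$. The two schemes have the same generic fiber, which is smooth by the hypothesis on the exponents.

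At a point of its special fiber, $Q'_\pi$ is defined in an affine space over $R$ by $\pi=\mu$, where $\mu$ is a monomial vanishing at the point. Now $\pi$ and the coordinates vanishing at the point are part of a regular system of parameters. So $Q'_\pi$ is regular. Since $Q'_\pi\to Q_\pi$ is an isomorphism over the generic points of the special fiber, the Cohen-Macaulay scheme $Q_\pi$ is normal. The inclusion $\rho^*\omega_Q\subset\omega_{Q'}$ gives by base change the same inclusion for $Q'_\pi\to Q_\pi$, and the lemma follows.
\end{proof}

\section{Toroidalization results for families}\label{s:tor}

In this section we work over $\Qb$. We refer to \cite{kkms}, \cite{kato} and \cite{ak} for toroidal embeddings and their cone complexes.

\subsection{Toroidal and semistable reduction}

\begin{thm}[{\cite[Theorem 2.1]{ak}, \cite[Theorem 1.1]{adk}}]\label{thm:ak}
Let $\cV\to H$ be a surjective morphism of projective varieties with geometrically integral generic fiber. There are birational morphisms $\cX\to\cV$ and $S\to H$ from smooth projective varieties, and simple normal crossings divisors on $\cX$ and $S$, such that the induced map $\cX\to S$ is a toroidal (that is, log smooth) morphism.
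\end{thm}

\begin{thm}[{\cite[Theorem 2.7]{alt}}]\label{thm:alt}
Let $\Sigma_\cX\to\Sigma_S$ be a map of cone complexes. There is a complex $\Sigma'_S$, obtained from $\Sigma_S$ by a projective subdivision and a passage to sublattices of finite index, and there is a projective subdivision $\Sigma'_\cX$ of $\Sigma_\cX\times_{\Sigma_S}\Sigma'_S$, with the following properties. Both complexes are regular. Every cone of $\Sigma'_\cX$ maps onto a cone of $\Sigma'_S$, and the map between their lattices is surjective.
\end{thm}

We apply Theorem \ref{thm:alt} to the cone complexes of the morphism $\cX\to S$ given by Theorem \ref{thm:ak}. Set $s=\dim S$.

\subsection{Monomial base changes}\label{ss:mono}
Fix a stratum of $S$ of codimension $q$, with cone $\sigma=\R^q_{\geq0}$. It is covered by finitely many {\it charts}. By this we mean affine open sets $U\subset S$ which meet only strata whose closure contains the given one, with \'etale coordinates $\xi_1,\dots,\xi_s$ such that $\xi_1,\dots,\xi_q$ are equations of the boundary components.

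Choose a chart $U$, a vector $k_0\in\sigma\cap\Z^q$, a subset $J\subset\{1,\dots,q\}$ and a $q$-dimensional cone $\tau\subset\sigma$ of $\Sigma'_S$. Let $e_1,\dots,e_q\in\sigma\cap\Z^q$ be the generators of $\tau$ which form a basis of its lattice. Let $B_1$ be a connected component of the subscheme of $U\times\Spec\Qb[t,u_1,\dots,u_s]$ defined by
\begin{equation}\label{eq:B1}
\xi_\lambda=t^{k_{0\lambda}}\prod_{j=1}^qu_j^{e_{j\lambda}}\quad(\lambda\leq q),\qquad \xi_\lambda=u_\lambda\quad(\lambda>q),
\end{equation}
and by $u_j\neq0$ for $j\in\{1,\dots,q\}\setminus J$. Then $(t,u_1,\dots,u_s)$ are \'etale coordinates on the affine variety $B_1$. Put $u_J=\prod_{j\in J}u_j$.

\begin{prop}\label{prop:Y1}
There is a smooth variety $Y_1$, projective and birational over the main component of $\cX\times_SB_1$, such that:
\begin{enumerate}
\item[(i)] the divisor of $tu_J$ on $Y_1$ has simple normal crossings support, and the map $(u_j)_{j\notin J}$ is smooth on $Y_1$ and on every stratum of this divisor;
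\item[(ii)] the divisor of $u_J$ is reduced on the open set $\{t\neq0\}$ of $Y_1$;
\item[(iii)] $Y_1\to B_1$ is smooth over $\{tu_J\neq0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Give $B_1$ the boundary $\{tu_J=0\}$. Since the matrix $(e_{j\lambda})$ is non-singular, $B_1\to S$ is log smooth. Let $\cX_1$ be the fiber product of $\cX$ and $B_1$ over $S$ in the category of fine saturated log schemes. It is the normalization of the main component of the usual fiber product. It is a toroidal embedding without self-intersection, log smooth over $B_1$. Its cones are faces of the fiber products of cones of $\cX$ and of $B_1$ over cones of $S$, and carry the fiber product lattices.

Pull back to the complex of $\cX_1$ the projective subdivision of $\Sigma_\cX$ underlying $\Sigma'_\cX$. At a point of $B_1$ where $t\neq0$, the cone of $B_1$ is identified, together with its lattice, with a face of $\tau\in\Sigma'_S$. Thus the new cones lying over $\{t\neq0\}$ are, with their lattices, cones of $\Sigma'_\cX$. They are regular, and the primitive generator of each of their rays maps to $0$ or to one of the $e_j$.

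Now resolve the complex by star subdivisions in the usual way, which leaves regular cones untouched. Let $Y_1\to\cX_1$ be the corresponding projective modification. The description of the rays gives (ii). The variety $Y_1$ is smooth, its boundary has simple normal crossings, and it is log smooth over $B_1$. This gives (iii). It also gives (i), because $B_1$ is log smooth over the space of the coordinates $(u_j)_{j\notin J}$ with empty boundary.
\end{proof}

\section{Restriction of ample models to curves}

We still work over $\Qb$. The first assertion of the next lemma is a form of the invariance of plurigenera; compare \cite{karu} and \cite[\S 4]{dfh}. The second one is what we shall carry over to positive characteristic.

\begin{lem}\label{lem:slice}
Let $f:Y\to B$, $D=K_Y+cA$ and $\varphi:Y\dra Z$ be as in \S\ref{ss:ample}, with $K_Z$ $\Q$-Cartier. Assume that $Y$ is Gorenstein, that $B$ is smooth and that $f$ has connected fibers. Set $n=\dim Y-\dim B$. Let $C\subset B$ be a smooth locally closed curve through a point $o$, such that $Y_C=Y\times_BC$ is a variety of dimension $n+1$ with canonical singularities. Then:
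\begin{enumerate}
\item[(i)] near $o$, the scheme $Z_C$ is the ample model of $K_{Y_C}+cA|_{Y_C}$ over $C$;
\item[(ii)] the fiber $Z_o$ has pure dimension $n$, and $\varphi^{-1}$ is an open immersion near each of its generic points.
\end{enumerate}
\end{lem}

\begin{proof}
Shrinking $B$ around $o$, choose a chain of smooth connected subvarieties from $B$ to $C$, each a principal divisor in the previous one. By the dimension hypothesis, their equations form a regular sequence on $Y$ along $f^{-1}(o)$. So their preimages are Gorenstein. They have rational singularities along $f^{-1}(o)$ by Elkik's theorem \cite{elkik}, applied successively starting from $Y_C$. After shrinking $B$ again they are all connected, normal and canonical.

Consider the first step. Let $Y'\subset Y$ and $Z'\subset Z$ be the pull-backs of the first hypersurface. As $\varphi$ is a birational contraction, $\varphi_*Y'=Z'$. Since $Z'\neq0$, it is a prime divisor, birational to $Y'$. By (\ref{eq:EG}),
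$$\alpha^*(K_Y+Y')=\beta^*(K_Z+Z')+E+G.$$
The pair $(Y,Y')$ is plt by inversion of adjunction. Hence $(Z,Z')$ is plt and $Z'$ is normal (\cite[5.50 and 5.51]{km}). As $Z'$ is a normal Cartier divisor, $K_{Z'}=(K_Z+Z')|_{Z'}$, and this divisor is $\Q$-Cartier.

We may assume that the strict transform $W'\subset W$ of $Y'$ is smooth. It is not a component of $E+G$. By adjunction,
$$K_{W'}-\beta^*K_{Z'}=(K_{W'}-\alpha^*K_{Y'})+E|_{W'}+G|_{W'}.$$
The left-hand side is exceptional over $Z'$, and the three terms on the right are effective. So $E|_{W'}$ is exceptional over $Z'$. Restricting (\ref{eq:E}) to $W'$, we see that $Z'$ is the ample model of $D|_{Y'}\sim_\Q K_{Y'}+cA|_{Y'}$. Moreover (\ref{eq:bs}) gives
$$\Bs(D|_{Y'})=\alpha(\Supp E\cap W')=\Bs(D)\cap Y'.$$
Thus $Y'\dra Z'$ satisfies the same hypotheses as $\varphi$. By induction we obtain (i), and also $\Bs(D|_{Y_C})=\Bs(D)\cap Y_C$.

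Let $\Pi$ be a component of $Z_o$. It is a divisor on $Z_C$, so it has dimension $n$. As $Y_C\dra Z_C$ is a birational contraction, $\Pi$ is the transform of a prime divisor of $Y_C$, whose generic point we call $\eta$. This divisor is not contracted, so $\eta\notin\Bs(D|_{Y_C})$, and therefore $\eta\notin\Bs(D)$. Hence $\varphi$ is a morphism near $\eta$. It is quasi-finite at $\eta$, because it is a map over $B$ whose restriction to $Y_C$ is a local isomorphism there. Zariski's main theorem now gives (ii).
\end{proof}

\section{Parametrizing sequences of degenerations}

Fix $(N,P,\ell,\eps)$. For each $i\geq1$, let $R_i$ be a strictly henselian discrete valuation ring in which $i!$ is invertible, with uniformizer $\pi_i$. Let $V_i$ be a variety of type $(N,P,\ell,\eps)$ over its fraction field. Whenever $\Lambda$ is enlarged, homomorphisms $\Lambda\to R_i$ extend to the new ring for all large $i$, since $R_i$ is strictly henselian. We start with $\Lambda=\Z$ and choose such extensions without further mention.

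\begin{prop}\label{prop:family}
After passing to a subsequence and enlarging $\Lambda$, there exist:
\begin{itemize}
\item a smooth affine $\Lambda$-scheme $B$, a closed subscheme $B_0$ and an open subscheme $B^\circ$;
\item a projective morphism $f:Y\to B$, a morphism $Y\to\P^N$ and a closed subscheme $\cW\subset\P^N\times B^\circ$;
\item morphisms $\gamma_i:\Spec R_i\to B$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item[(a)] Over $\Qb$, $Y$ is a Gorenstein variety with canonical singularities, $f$ is surjective with connected fibers, and $\dim Y-\dim B=n$.
\item[(b)] Over $\Qb$, $f^{-1}(B^\circ)$ maps birationally onto $\cW$, which has canonical singularities and satisfies $\omega^{[\ell]}_{\cW/B^\circ}\cong\cO_\cW(\eps)$.
\item[(c)] $\gamma_i$ sends the closed point to $B_0$ and the generic point to $B^\circ$, and pulls $\cW$ back to $V_i$.
\item[(d)] $Y_{\gamma_i}=Y\times_B\Spec R_i$ is integral, normal and flat over $R_i$, and has canonical singularities.
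\item[(e)] Every point of $B_0(\Qb)$ lies on a smooth locally closed curve $C\subset B_{\Qb}$ such that $Y_C$ is a variety of dimension $n+1$ with canonical singularities.
\end{enumerate}
\end{prop}

The proof occupies the next three subsections.

\subsection{The parameter space}
Let $h_i$ be the point defined by $V_i$ in the Hilbert scheme of $\P^N_\Z$ with polynomial $P$. Choose a closed subset $H$ which is minimal among those containing $h_i$ for infinitely many $i$, and keep only these indices. Then $H$ is irreducible, and any dense open subset of $H$ contains $h_i$ for all large $i$. It dominates $\Spec\Z$, because $i!$ is invertible in $R_i$. Give it the reduced structure. After enlarging $\Lambda$ and passing to a component and a subsequence, $H_{\Qb}$ is a variety. Let $\cV\to H$ be the universal family.

Its generic fiber is of type $(N,P,\ell,\eps)$. Indeed, geometric integrality, geometric normality and the existence of an isomorphism $\omega^{[\ell]}\cong\cO(\eps)$ are constructible conditions, and the $h_i$ are dense. Furthermore, a resolution of the generic fiber extends to a simultaneous resolution over a dense open set, with constant discrepancies. These are non-negative, since the $V_i$ have canonical singularities.

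Apply Theorems \ref{thm:ak} and \ref{thm:alt} to $\cV_{\Qb}\to H_{\Qb}$. Spread out over $\Lambda$ the morphism $\cX\to S$, the strata of $S$, and finitely many charts covering each stratum. Choose a dense open set $H^\circ\subset H$ over which $S\to H$ is an isomorphism, and such that over $\Qb$ the family $\cV|_{H^\circ}$ has canonical singularities and $\omega^{[\ell]}_{\cV/H}\cong\cO(\eps)$ on it.

For large $i$ we have $h_i\in H^\circ$, and $h_i$ is not in the boundary of $S$. By properness we get morphisms $\Spec R_i\to S$. Passing to a subsequence, their closed points lie in one stratum and in one of its charts $U$. We use the notation of \S\ref{ss:mono}.

\subsection{Separating the unbounded orders}
Let $k_i\in\sigma\cap\Z^q$ be the vector of the valuations of $\xi_1,\dots,\xi_q$ in $R_i$. We may assume that all the $k_i$ lie in one $q$-dimensional cone $\tau\subset\sigma$ of $\Sigma'_S$. Each $k_i$ is the sum of a non-negative integral combination of the $e_j$ and of a point of $\Z^q$ in their fundamental parallelepiped. Passing to a subsequence, the latter point is constant, and each coefficient of the combination is constant or tends to infinity. Collecting the constant terms we get
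$$k_i=k_0+\sum_{j\in J}d_{ij}e_j,\qquad\text{with } \lim_{i\to\infty}d_{ij}=\infty\ \text{ for all }j\in J.$$
Write $\xi_\lambda=\pi_i^{k_{i\lambda}}\theta_{i\lambda}$ in $R_i$, for $\lambda\leq q$. For large $i$ the determinant of $(e_{j\lambda})$ is invertible in $R_i$. So there are units $\eta_{ij}$ with $\prod_j\eta_{ij}^{e_{j\lambda}}=\theta_{i\lambda}$. The equations (\ref{eq:B1}) are then solved in $R_i$ by
\begin{equation}\label{eq:arc}
t=\pi_i,\qquad
u_j=\begin{cases}\pi_i^{d_{ij}}\eta_{ij}&\text{if }j\in J,\\ \eta_{ij}&\text{if }j\leq q,\ j\notin J,\\ \xi_j&\text{if }j>q.\end{cases}
\end{equation}
After enlarging $\Lambda$ and passing to a subsequence, these points lie on the same geometric component $B_1$.

Let $Y_1\to B_1$ be given by Proposition \ref{prop:Y1}. On $Y_1$ write
$$\ddiv(t)=\Phi,\qquad \ddiv(u_j)=\Gamma_j+\Phi_j\quad(j\in J),$$
where $\Phi_j$ is supported on $\Phi$, and $\Gamma_j$ has no component in common with $\Phi$. The divisor $\sum_{j\in J}\Gamma_j$ is reduced. Spread everything out, so that the conclusions of Proposition \ref{prop:Y1} hold relatively over $\Lambda$ and the multiplicities of $\Phi$ are invertible in $\Lambda$.

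\subsection{The family and its slices}
Fix an integer $\nu$ such that $\nu\Phi-\Phi_j\geq\Phi$ for all $j\in J$. Let $f_j$ and $g_j$ be the functions $u_j$ and $t^\nu$, regarded as sections of $\cO_{Y_1}(-\Phi_j)$. Their divisors as such are $\Gamma_j$ and $\nu\Phi-\Phi_j$. With new variables $(w_j)_{j\in J}$, define
\begin{align*}
B&=\{u_j=t^\nu w_j,\ j\in J\}\subset B_1\times\A^J,\\
Y&=\{f_j=w_jg_j,\ j\in J\}\subset Y_1\times\A^J.
\end{align*}
The functions $t$, $(w_j)_{j\in J}$, $(u_j)_{j\notin J}$ are \'etale coordinates on $B$. The scheme $Y$ is closed in $Y_1\times_{B_1}B$, so it is projective over $B$. It maps to $\P^N$ through $\cV$. Over $\{t\neq0\}$ the morphism $Y\to B$ coincides with $Y_1\to B_1$.

Let $B_0$ be defined by $t=0$ and $w_j=0$ for $j\in J$. Let $B^\circ$ be the part of $\{t\prod w_j\neq0\}$ lying over $H^\circ$, and set $\cW=\cV\times_HB^\circ$. The morphism $B^\circ\to H^\circ$ is smooth over $\Qb$, so (b) holds. For large $i$ we have $d_{ij}>\nu$ for all $j\in J$. Then (\ref{eq:arc}), together with $w_j=\pi_i^{d_{ij}-\nu}\eta_{ij}$, defines a morphism $\gamma_i$ satisfying (c).

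Consider a point of $Y$ where $t=0$. Let $x$ and $y$ be local equations of the components of $\Phi$ and of $\sum\Gamma_j$ through its image in $Y_1$. Every $g_j$ vanishes at the point, hence so does every $f_j$. The equations of $Y$ therefore read
\begin{equation}\label{eq:local}
\prod_{i\in I_j}y_i=(\text{unit})\cdot w_j\,x^{c_j},\qquad j\in J,
\end{equation}
where the $I_j$ are non-empty and disjoint, and the $x^{c_j}$ are monomials. In each equation the unit can be absorbed in one of the $y_i$, and so can $w_j$ if it does not vanish at the point. By Lemma \ref{lem:toric} (i), $Y_{\Qb}$ is Gorenstein with canonical singularities, and $\{t\neq0\}$ is dense in it. So it is a variety. The generic fiber of $f$ is geometrically integral of dimension $n$, and (a) follows. Enlarging $\Lambda$, all the fibers of $f$ are geometrically connected.

Finally, let $R$ be any discrete valuation ring, and let $\gamma:\Spec R\to B$ be such that $\gamma^*t=\pi$ is a uniformizer and $\gamma^*w_j\neq0$ for all $j\in J$. The generic fiber of $Y_\gamma$ is smooth, by Proposition \ref{prop:Y1} (iii). The scheme $Y_\gamma$ is open in the subscheme of $Y_1\otimes_\Lambda R$ defined by
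$$u_j=\gamma^*u_j\quad(j\notin J),\qquad t=\pi,\qquad f_j=(\gamma^*w_j)\,g_j\quad(j\in J).$$
Work near a point of the special fiber. By Proposition \ref{prop:Y1} (i), the first group of equations defines a smooth $R$-scheme on which $x$ and $y$ are part of a system of \'etale coordinates. Extracting a root of a unit, we may assume that $t$ is a monomial $\mu_0$ in $x$. Each $\gamma^*w_j$ is a unit times a power of $\pi$, and on $\{t=\pi\}$ we may replace $\pi$ by $\mu_0$. In view of (\ref{eq:local}), $Y_\gamma$ is \'etale locally one of the schemes $Q_\pi$ of Lemma \ref{lem:toric} (ii). Hence it is flat and normal, with canonical singularities. Being connected, it is integral.

Taking $\gamma=\gamma_i$ we get (d). For (e), given $o\in B_0(\Qb)$, take the curve $C$ defined near $o$ by $w_j=t$ for $j\in J$ and $u_j=u_j(o)$ for $j\notin J$, and apply the above to $R=\cO_{C,o}$. Proposition \ref{prop:family} is proved.\hfill$\Box$

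\section{Construction of the models}

\subsection{Proof of Theorem \ref{thm:type}}\label{ss:proof}
An $r$-model gives an $rm$-model for every $m\geq 1$. So, if the theorem fails, there are discrete valuation rings in which $i!$ is invertible, and varieties of the given type over their fraction fields which have no $i!$-model. Let $R_i$ be the strict henselizations and $V_i$ the base changes, and apply Proposition \ref{prop:family}. We shall find one integer $r$ such that, for all large $i$ in the subsequence, $V_i$ has an $r$-model satisfying the hypotheses of Lemma \ref{lem:descent}. As $r$ divides $i!$ for large $i$, this will be a contradiction.

\smallskip
{\it Step 1: the ample model in characteristic zero.}
Work over $\Qb$, and let $A$ be the pull-back to $Y$ of a general hyperplane. We claim that there is a rational number $c\geq0$, with $c+\eps/\ell>0$, such that $K_Y+cA$ has an ample model $\varphi:Y\dra Z$ over $B$ and
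\begin{equation}\label{eq:claim}
K_Z\text{ is $\Q$-Cartier},\qquad c\,(\ell K_Z-\eps A_Z)\text{ is semiample over }B,
\end{equation}
where $A_Z=\varphi_*A$. For $\eps=1$ take $c=0$ and the canonical model, which exists by \cite{bchm}.

For $\eps\leq0$ put $c_0=-\eps/\ell$, and choose an effective $\Delta\sim_\Q A$ such that $(Y,2\Delta)$ is klt. By (b), over $B^\circ$ the divisor $K_Y+c_0\Delta$ is relatively $\Q$-linearly equivalent to an effective divisor which is exceptional over $\cW$. A minimal model over $\cW$ contracts this divisor, so it is a good minimal model over $B^\circ$. By \cite[Theorem 1.1]{hx}, a klt pair which has a good minimal model over a dense open subset of the base has one over the whole base. Let $(Y^m,c_0\Delta^m)$ be such a model, with $Y^m$ $\Q$-factorial, and let $Y^m\to B'$ be the contraction over $B$ defined by $K_{Y^m}+c_0\Delta^m$.

For $c>c_0$ close to $c_0$, the pair $(Y^m,c\Delta^m)$ is klt. The strict inequalities between the discrepancies of the divisors contracted by $Y\dra Y^m$ persist, so it has the same relative log canonical ring as $(Y,c\Delta)$. By \cite{bchm} it has an ample model $Z$ over $B'$. This is the ample model of the relatively big divisor $\Delta^m$, so it does not depend on $c$. On $Z$, the divisor $A_Z$ is $\Q$-Cartier and ample over $B'$, while $K_Z+c_0A_Z$ is the pull-back of a divisor on $B'$ which is ample over $B$. So $K_Z+cA_Z$ is ample over $B$ if $c$ is close enough to $c_0$, and $Z$ is then the ample model of $K_Y+cA$ over $B$. This proves the claim.

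By (b), over $B^\circ$ we have $Z=\cW$, and $A_Z$ is a hyperplane section there. Let $m$ be the Cartier index of $K_Z$. Choose a positive integer $a$ so divisible that $a$ and $b=ac$ are multiples of $\ell m$, and that
$$M=\cO_Z(aK_{Z/B}+bA_Z)\qquad\text{and}\qquad \Theta=\cO_Z(b(\ell K_{Z/B}-\eps A_Z))$$
are line bundles, the first very ample and the second generated over $B$. Set $r=\eps a/\ell+b>0$. Then
\begin{equation}\label{eq:theta}
\cO_Z(\ell rK_{Z/B})\cong M^{\otimes\eps}\otimes\Theta.
\end{equation}

\smallskip
{\it Step 2: spreading out.}
Let $Z^\flat\subset Z$ be the largest open set on which $\varphi^{-1}$ is an open immersion. By (e) and Lemma \ref{lem:slice}, for every $o\in B_0(\Qb)$ the fibers $Y_o$ and $Z_o$ have pure dimension $n$, and $Z^\flat\cap Z_o$ is dense in $Z_o$. Since $Y$ and $Z$ are Cohen-Macaulay, they are flat over a neighborhood of $B_0$.

Let $W$ be the normalized graph of $\varphi$, with projections $\alpha$ to $Y$ and $\beta$ to $Z$. By (\ref{eq:EG}) and (\ref{eq:E}) there are homomorphisms
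\begin{equation}\label{eq:maps}
\beta^*\cO_Z(mK_{Z/B})\to\alpha^*\omega_{Y/B}^{\otimes m},\qquad
\beta^*M\to\alpha^*\big(\omega_{Y/B}^{\otimes a}(b)\big),
\end{equation}
which are the identity over $Z^\flat$.

After enlarging $\Lambda$, all these schemes, line bundles and maps are defined over $\Lambda$, and the following hold.
\begin{itemize}
\item Over a neighborhood of $B_0$, $Y$ is flat with Gorenstein fibers and $Z$ is flat with Cohen-Macaulay fibers.
\item $Z^\flat$ is dense in every fiber of $Z$ over $B_0$.
\item The line bundle $\cO_Z(mK_{Z/B})$ agrees with $\omega_{Z/B}^{\otimes m}$ on the open set where $Z\to B$ is flat with Gorenstein fibers.
\item Over $B^\circ$ we have $Z=\cW$ and $M=\cO_Z(aK_{Z/B})(b)$, and $\varphi$ is the given morphism to $\cW$.
\item $M$ is very ample and $\Theta$ is generated over $B$, and (\ref{eq:theta}) holds.
\end{itemize}

\smallskip
{\it Step 3: the slices of $Z$.}
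Take $i$ large, drop it from the notation, and set
$$X=Z\times_B\Spec R,\qquad L=M|_X.$$
As $\gamma$ sends the closed point to $B_0$, it factors through every neighborhood of $B_0$. So $X$ is flat, projective and Cohen-Macaulay. Its generic fiber is $V$, hence $X$ is integral. The preimage $X^\flat\subset X$ of $Z^\flat$ contains the generic points of the special fiber, and it is isomorphic to an open subset of the normal scheme $Y_\gamma$. Since $V$ is normal too, $X$ is regular in codimension one, and therefore normal.

The morphism $X\to\Spec R$ is thus Gorenstein outside a closed subset of codimension at least two. Relative dualizing sheaves commute with base change, so $\cO_Z(mK_{Z/B})|_X=\omega_X^{[m]}$. In particular the latter sheaf is invertible.

Let $W_\gamma$ be the closure of $X^\flat$ in $W\times_B\Spec R$. It is proper and birational over both $X$ and $Y_\gamma$. Let $\mu:X'\to X$ be proper and birational, with $X'$ normal. To test the definition of canonical singularities we may assume that $X'$ dominates $W_\gamma$. Call $\mu':X'\to Y_\gamma$ the induced morphism. The first map in (\ref{eq:maps}) and property (d) give
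$$\mu^*\omega_X^{[m]}\subset\mu'^*\omega_{Y_\gamma}^{\otimes m}\subset\omega_{X'}^{[m]}.$$
Hence $X$ has canonical singularities.

We have $L|_V=\omega_V^{[a]}(b)\cong\cO_V(r)$. The line bundle $\Theta|_X$ is globally generated and trivial on $V$. Its sections form a free $R$-module of rank one, so it is trivial. By (\ref{eq:theta}) we get $\omega_X^{[\ell r]}\cong L^{\otimes\eps}$. Thus $(X,L)$ is an $r$-model of $V$.

It remains to check the last hypothesis of Lemma \ref{lem:descent}. The scheme $Y_\gamma$ is proper and birational over $\overline V$. As it is normal, the second map in (\ref{eq:maps}) gives
$$H^0(X,L^{\otimes k})\subset H^0(Y_\gamma,\omega_{Y_\gamma}^{\otimes ak}(bk)).$$
Conversely, an element of the right-hand side is a rational section of $L^{\otimes k}$ which is regular on $V$ and on $X^\flat$. These two open sets contain all the points of codimension one of $X$, so the section is regular. The two modules are therefore equal, and Theorem \ref{thm:type} is proved.\hfill$\Box$

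\subsection{Proof of Theorem \ref{thm:main}}
Complex varieties of general type of dimension $n$ and volume at most $v$ are birationally bounded (\cite[Corollary 1.2]{hm}; see also \cite{taka}, \cite{tsu}). By finite generation \cite{bchm} and the invariance of plurigenera \cite{siu}, their canonical models form a bounded family. So, over any field of characteristic zero, the canonical model of such a variety has a pluricanonical embedding of one of finitely many types $(N,P,\ell,1)$. Theorem \ref{thm:type} now gives (i).

By \S\ref{ss:can}, the ring in (ii) is $\bigoplus_{k\geq 0}H^0(X,\omega_X^{[k]})$. It is finitely generated because $\omega_X^{[r]}$ is an ample line bundle.

For (iii) we first treat complex curves. By \cite[Theorem 1.3]{hmx} there is $\delta_n>0$ such that $(K_T+\Delta_T)^n\geq\delta_n$ for every $n$-dimensional projective lc pair with $K_T+\Delta_T$ ample and with coefficients in $\{1-1/k:k\geq1\}\cup\{1\}$. Set $C_n=1/\delta_n$.

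\begin{lem}\label{lem:mult}
Let $X\to C$ be a relative canonical model over a smooth complex curve, whose general fiber has dimension $n$ and volume at most $v$. The components of any fiber $X_o$ have multiplicity at most $C_nv$.
\end{lem}

\begin{proof}
Take a log resolution of $(X,X_o)$, with the reduced fiber over $o$ as boundary. Let $(X',\Delta')$ be its log canonical model over $C$. It exists by \cite{bchm}, since subtracting a small multiple of the fiber makes the pair klt. Write $X'_o=\sum m_jT_j$, so that $\Delta'=\sum T_j$. By adjunction to the normalizations of the $T_j$,
$$v\geq\sum_jm_j\,(K_{X'}+\Delta')^n\cdot T_j\geq\delta_n\sum_jm_j.$$
Hence $m=\max m_j\leq C_nv$.

Take a common resolution $\alpha:W\to X'$, $\beta:W\to X$, and set
$$G=\alpha^*(K_{X'}+\Delta')-\beta^*\big(K_X+\tfrac1mX_o\big).$$
Then $-G$ is $\alpha$-nef, and
$$\alpha_*G=\big(\Delta'-\tfrac1mX'_o\big)+\alpha_*(K_W-\beta^*K_X)\geq0.$$
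So $G\geq0$ by the negativity lemma. Since $(X',\Delta')$ is lc, so is $(X,\frac1mX_o)$, and the multiplicities of $X_o$ are at most $m$.
\end{proof}

Suppose that (iii) fails for every multiple of $r$. We get a sequence of counterexamples of a fixed type $(N,P,\ell,1)$, over rings in which $i!$ is invertible. Apply the construction of \S\ref{ss:proof} to it. By (e), Lemma \ref{lem:slice} (i) and Lemma \ref{lem:mult}, the fibers of $Z$ over $B_0(\Qb)$ have multiplicities at most $C_nv$. The volume hypothesis of Lemma \ref{lem:mult} holds here because $Z$ is flat near $B_0$. This bound on the geometric fibers is a constructible condition, so it holds over all of $B_0$ after enlarging $\Lambda$. By uniqueness, for large $i$ the slices $Z\times_B\Spec R_i$ are the base changes to $R_i$ of the canonical models of our counterexamples. This contradiction proves (iii).\hfill$\Box$

\subsection{Proofs of Theorem \ref{thm:fano} and Corollary \ref{cor:global}}
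By \cite[Theorem 1.1]{bab}, Fano varieties of dimension $n$ with canonical singularities form a bounded family in characteristic zero. Each of them has therefore an anti-pluricanonical embedding of one of finitely many types $(N,P,\ell,-1)$. Theorem \ref{thm:fano} follows from Theorem \ref{thm:type}.

Let finally $V$ be of type $(N,P,\ell,\pm1)$ over a number field $F$. Spreading out $V$ and a resolution of it, we see that its closure in $\P^N$ is a model of the required kind over a dense open subset of $\Spec\cO_F[1/r]$. At each of the finitely many remaining primes, the model over the local ring extends to a Zariski neighborhood, and agrees with the previous one on a punctured neighborhood. These models glue to a proper scheme over $\cO_F[1/r]$, which is projective because $\omega^{[\pm r]}$ is relatively very ample.\hfill$\Box$

\end{document}
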